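\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\e}{\mathrm e}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\KL}{\operatorname{KL}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\bz}{\mathbf z}
\newcommand{\bh}{\mathbf h}
\newcommand{\bg}{\mathbf g}

\title{Infinite-dimensional compressed sensing:\\ $L^2$ instance optimality from the optimal number of samples}
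\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the approximation of a function from independent random samples by weighted $\ell^1$ minimization over $N$ orthonormal functions. Let $M$ be the weighted sparsity that Adcock's recovery guarantee assigns to an unknown index set $\Delta$. We show that $m\gtrsim M\log(N/\epsilon)$ samples suffice for a convex program to attain, up to a universal constant and with probability $1-\epsilon$, the error of best $L^2$ approximation from $\Delta$. The weights and the square-integrable function are arbitrary, no tail estimate is supplied, and there is no truncation term. The number of samples is optimal in general, and lies below the threshold for restricted isometry. In particular, we obtain $\ell^2/\ell^2$ sparse Fourier recovery on every finite abelian group from $O(k\log N)$ samples, where the best dimension-free bound was $O(k\log k\log N)$. Under the same measurement condition we also improve the error bound for the original, interpolatory decoder. Its bound retains a factor $\sqrt{\log M}$, which we prove cannot be removed.
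\end{abstract}

\section{Introduction}

Suppose that a function of many variables is expensive to evaluate, but is well approximated by a few terms of an orthonormal expansion. If the set $\Delta$ of relevant indices is known, one can fit those terms by least squares. Compressed sensing (CS) aims to do nearly as well when $\Delta$ is unknown. In \cite{A}, Adcock gave a guarantee of this kind for weighted $\ell^1$ minimization. It allows infinite expansions and very general weights, and requires no estimate of the expansion tail.

Two costs separate this guarantee from the ideal. The first is in the number of samples, which contains a product of logarithms. The second is in the error, which is controlled by a weighted $\ell^1$ norm of the tail and by truncation terms, rather than by the $L^2$ distance to the span of $\Delta$. Results based on the restricted isometry property (RIP) give better errors. However, the RIP of order $k$ can require $k\log k\log N$ samples, so that route cannot remove the first cost.

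In this paper we remove both costs at once. We use a square-root LASSO with a robust data-fitting term, and we also treat the usual square-root LASSO. For the decoder of \cite{A} we improve both the measurement condition and the error, and we identify the logarithmic loss that this decoder must incur.

Earlier work and our contributions are described in \S\ref{s:back}. Notation, decoders and examples are set out in \S\ref{s:prelim}--\S\ref{s:examples}. We state the main theorems in \S\ref{s:main}, discuss their consequences and sharpness in \S\ref{s:cons}, and prove them in \S\ref{s:proof}.

\section{Background and overview}\label{s:back}

\subsection{Previous work}

The notation below is defined in \S\ref{s:prelim} and \S\ref{s:dec}. Let $s=|\Delta|_w\ge1$, and suppose that $w_i\ge1$ outside $\Delta$. The main theorem of \cite{A} states that if
\begin{equation}\label{oldm}
m\gtrsim M\log(\epsilon^{-1})\log(2N\sqrt s),
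\end{equation}
then, with probability $1-\epsilon$, constrained weighted $\ell^1$ minimization satisfies
\begin{equation}\label{olderr}
\|x-\hat x\|\lesssim\lambda\sqrt s\left(\eta/\sqrt m+\|x-P_Kx\|_{1,u}\right)+\|x-P_\Delta x\|_{1,w}+T_{K,w}(x),
\end{equation}
where $\lambda=1+\sqrt{\log(\epsilon^{-1})}/\log(2N\sqrt s)$. To compare with other work, consider a uniformly bounded system with unit weights and $|\Delta|=k$, so that $M\asymp k$.

\emph{Nonuniform guarantees.} Exact recovery of a fixed sparse vector from $O(k\log(N/\epsilon))$ Fourier samples goes back to \cite{CRT}. The usual stable versions, proved with dual certificates, have an unnormalized $\ell^1$ tail as in \eqref{olderr}; see \cite[Ch.~12]{FR}. Cand\`es and Plan \cite{CP} use a weak form of the RIP to divide this tail by $\sqrt k$. At $m\asymp k\log N$ their error bound loses a polylogarithmic factor.

\emph{Uniform guarantees.} The RIP holds with $O(k\log^2k\log N)$ samples \cite{HR,BDJR}. Weighted theories appear in \cite{RW,CDTW}, and decoders that need no tail estimate in \cite{ABB,ABW}. Adcock, Brugiapaglia and Gupta \cite{ABG} recently replaced the $L^\infty$ truncation error by $L^2$ quantities at this sample size. Burstein, Iosevich and Krause \cite{BIK} proved the RIP for flat unitary matrices with $O(k\log(2k)\log(2\e N/k))$ rows. This matches the lower bound of \cite{BLLMR} for Walsh matrices.

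\emph{Instance optimality in $L^2$.} A bound by the best $k$-term error in $\ell^2$ is possible with few measurements only for a fixed signal, in probability \cite{CDD}. For Fourier sampling, Indyk and Kapralov \cite{IK} achieve it with $O_d(k\log N)$ specially designed samples, where the constant grows at least exponentially in the dimension $d$. The best dimension-free count that we know for general groups is $O(k\log k\log N)$ \cite{NSW,CL,BIK}. On the Boolean cube, $O(k\log N(\log\log N)^2)$ designed samples suffice; see \cite{AZKK} and the account in \cite{CL}. Cheraghchi and Lyu \cite{CL}, whose focus is sublinear-time decoding, list the remaining $\log k$ gap as an open question.

\subsection{Contributions}

The following is the noiseless case of our main result, Theorem \ref{t:main}.

\begin{theorem}
Let $f\in L^2_\nu(D)$, let $\emptyset\ne\Delta\subseteq I_K$, and let $f_\Delta$ be the orthogonal projection of $f$ onto $\operatorname{span}\{\phi_i:i\in\Delta\}$. If $m\gtrsim M\log(2N/\epsilon)$, then the approximation $\hat f$ computed by the convex program \eqref{robust} satisfies
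\[
\|f-\hat f\|_{L^2_\nu}\lesssim\|f-f_\Delta\|_{L^2_\nu}
\]
with probability at least $1-\epsilon$.
\end{theorem}

\noindent 1. \emph{One logarithm.} The quantity $M$ is the one in \eqref{oldm}, but the product of logarithms becomes a sum. No decoder can do better in general (Proposition \ref{p:lower}).

\medskip\noindent 2. \emph{The best $L^2$ error.} All tail and truncation terms in \eqref{olderr} are replaced by $\|f-f_\Delta\|_{L^2_\nu}$. The coefficients need not be summable, and the weights need no lower bound.

\medskip\noindent 3. \emph{Fewer samples than the RIP needs.} For Fourier sampling we close the $\log k$ gap in sample complexity (Corollary \ref{c:fourier}). The decoder is a convex program in $N+m$ variables; we make no claim of sublinear running time.

\medskip\noindent 4. \emph{A sharp result for the interpolatory decoder.} For the decoder of \cite{A} we prove the same measurement condition, and we reduce \eqref{olderr} by a factor of order $\max\{1,\sqrt{s/\log(2M)}\}$ (Theorem \ref{t:bp}). The logarithm here is necessary (Theorem \ref{t:bplower}).

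\section{Preliminaries}\label{s:prelim}

We use the setting of \cite{A}. Let $\{\phi_i\}_{i\in I}$ be an at most countable orthonormal system in $L^2_\nu(D)$. Let $\mu$ be a probability density that is positive wherever $\nu$ is, and assume that
\[
u_i:=\max\Big\{1,\ \sup_{t\in D}\sqrt{\nu(t)/\mu(t)}\,|\phi_i(t)|\Big\}<\infty,\qquad i\in I.
\]
For $f\in L^2_\nu(D)$ put $x_i=\ip f{\phi_i}_{L^2_\nu}$ and $f_\Delta=\sum_{i\in\Delta}x_i\phi_i$. We write $\|\cdot\|$ for the Euclidean or spectral norm, $P_T$ for the coordinate projection onto $T$, and $P_T^\perp$ for its complement. For positive weights $w$ let
\[
\|z\|_{1,w}=\sum_iw_i|z_i|,\qquad |T|_w=\sum_{i\in T}w_i^2 .
\]
The constants implied by $\lesssim$, $\gtrsim$ and $\asymp$ are universal. We have not tried to make them small.

Fix a finite set $I_K\subseteq I$, and put $N=|I_K|$ and $P_K=P_{I_K}$. The points $t_1,\dots,t_m$ are independent with density $\mu$. The data and the $m\times N$ measurement matrix are
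\[
y_i=\sqrt{\nu(t_i)/\mu(t_i)}\,f(t_i)+e_i,\qquad U_{ij}=\sqrt{\nu(t_i)/\mu(t_i)}\,\phi_j(t_i),\quad j\in I_K.
\]
The noise satisfies $\|e\|\le\eta$ for a fixed $\eta\ge0$, and may depend on the points in any way.

Given $\emptyset\ne\Delta\subseteq I_K$, a number $s\ge\max\{|\Delta|_w,1\}$ and $0<\epsilon\le1/2$, define
\begin{equation}\label{Mdef}
\kappa=\max_{i\in I_K\setminus\Delta}\frac{u_i}{w_i},\qquad M=|\Delta|_u+\kappa^2s,\qquad p=\log(2N/\epsilon),
\end{equation}
with $\kappa=0$ if $\Delta=I_K$. For the least allowed $s$, the number $M$ is the quantity $\mathcal M(\Delta;u,w)$ of \cite{A}. Note that $M\ge1$ and $\e^p\ge4N$.

\section{Weighted $\ell^1$ minimization}\label{s:dec}

The decoder of \cite{A}, which interpolates the data when $\eta=0$, is
\begin{equation}\label{bp}
\min_{z\in\C^{I_K}}\|z\|_{1,w}\quad\text{subject to}\quad\|Uz-y\|\le\eta.
\end{equation}
Its truncation term $T_{K,w}(x)$ is the least value of $\|x-z\|_{1,w}$ over feasible $z$. The weighted square-root LASSO \cite{BCW,ABB} is
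\begin{equation}\label{sr}
\min_{z\in\C^{I_K}}\ \frac18\sqrt{\frac ms}\,\|z\|_{1,w}+\|Uz-y\|.
\end{equation}
A function with small $L^2$ norm can take a few very large values on the sample. To discount these we add a second variable:
\begin{equation}\label{robust}
\min_{z\in\C^{I_K},\ b\in\C^m}\ \frac18\sqrt{\frac ms}\,\|z\|_{1,w}+\|Uz+b-y\|+\frac{\|b\|_1}{16\sqrt p}.
\end{equation}
This data-fitting term is a form of Huber's criterion with concomitant scale; see \cite{Owen}. Neither \eqref{sr} nor \eqref{robust} uses $\Delta$, $\eta$ or any estimate of the tail. By a minimizer of \eqref{robust} we mean its $z$-component $\hat x$, and we put $\hat f=\sum_{i\in I_K}\hat x_i\phi_i$.

\section{Main examples}\label{s:examples}

\emph{Characters.} Let $D$ be a finite abelian group, with $\mu=\nu$ uniform and $\{\phi_i\}$ its characters. Then $u_i=1$. For $D=\F_2^n$ this is the Walsh system $\phi_i(t)=(-1)^{i\cdot t}$. If $W\subseteq\F_2^n$ is a subspace, the coefficient vector $1_W/|W|$ represents the function $1_{W^\perp}$.

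\medskip\noindent\emph{Polynomials.} Consider tensor Chebyshev or Legendre polynomials on $(-1,1)^d$, with $\mu=\nu$. A set $\Delta\subseteq\mathbb N_0^d$ is \emph{lower} if it is closed under decreasing any coordinate. A lower set with at most $k$ elements satisfies $|\Delta|_u\le k^\theta$, where $\theta=\log3/\log2$ for Chebyshev and $\theta=2$ for Legendre polynomials \cite{CCMNT}. It lies in the hyperbolic cross $I_k^{HC}=\{i:\prod_j(i_j+1)\le k\}$. As recorded in \cite{A},
\begin{equation}\label{hc}
|I^{HC}_k|\le\min\{2k^34^d,\ \e^2k^{2+\log_2d}\}.
\end{equation}

\section{Main results}\label{s:main}

Our measurement condition is
\begin{equation}\label{mcond}
m\ge C_0\,M\log(2N/\epsilon),
\end{equation}
where $C_0$ is a sufficiently large universal constant. Define
\[
\ell=\log\big(2\min\{N,m/p\}\big),\qquad\Lambda=1+\sqrt{Mp\,\ell/m}.
\]
Write $a=m/(Mp)\ge1$. Since $\ell\le\log(2Ma)$, we always have $\Lambda\lesssim\sqrt{\log(2M)}$, and $\Lambda\lesssim1$ once $a\ge\log(2M)$. Since $\ell\le p$, we also have $\Lambda\le2\sqrt p$.

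\subsection{General recovery guarantee}

\begin{theorem}\label{t:main}
Let $w$ be any positive weights, let $f\in L^2_\nu(D)$, and let $\Delta,s,\epsilon$ be as in \eqref{Mdef}. Assume \eqref{mcond}, and put $\mathcal E=\|f-f_\Delta\|_{L^2_\nu}$. With probability at least $1-\epsilon$, for every $e$ with $\|e\|\le\eta$, every minimizer $\hat x$ of \eqref{robust} satisfies
\begin{equation}\label{mainerr}
\|f-\hat f\|_{L^2_\nu}+\frac{\|\hat x-P_\Delta x\|_{1,w}}{\sqrt s}+\frac{\|\hat x-P_\Delta x\|_{1,u}}{\sqrt M}\lesssim\mathcal E+\Lambda\frac\eta{\sqrt m}.
\end{equation}
The same statement holds for the square-root LASSO \eqref{sr}, with $\mathcal E$ replaced by
\[
\mathcal E'=\min\Big\{\epsilon^{-1/2}\mathcal E,\ \ \mathcal E+\sqrt{p/m}\,\big\|\sqrt{\nu/\mu}\,(f-f_\Delta)\big\|_{L^\infty}\Big\}.
\]
\end{theorem}

\begin{remark}
The factor $\Lambda$ multiplies only adversarial noise, and we do not claim that it is optimal there. If the pairs $(t_i,e_i)$ are i.i.d., then for \eqref{robust} the noise term can be replaced by $(\E|e_1|^2)^{1/2}$. To see this, run the proof on $D\times\C$ with the noise included in $f$. The proof uses only the $L^2$ distance from the sampled function to $f_\Delta$.
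\end{remark}

\subsection{A guarantee for the interpolatory decoder}

\begin{theorem}\label{t:bp}
Let $f=\sum_ix_i\phi_i$ with $\|x\|_{1,w}$ and $\|x\|_{1,u}$ finite, and assume \eqref{mcond}. With probability at least $1-\epsilon$, for every $e$ with $\|e\|\le\eta$, every minimizer $\hat x$ of \eqref{bp} satisfies
\begin{equation}\label{bperr}
\|x-\hat x\|\lesssim\Lambda\left(\frac\eta{\sqrt m}+\|x-P_Kx\|+\frac{\|x-P_Kx\|_{1,u}}{\sqrt M}+\frac{\|x-P_\Delta x\|_{1,w}+T_{K,w}(x)}{\sqrt s}\right).
\end{equation}
If $w_i\ge1$ on $I_K\setminus\Delta$, then $\Lambda$ may be replaced by $\min\{\Lambda,\sqrt s\}$.
\end{theorem}

Condition \eqref{oldm} implies \eqref{mcond}, up to a constant. By its last assertion, Theorem \ref{t:bp} therefore contains \eqref{olderr}, with $\lambda$ replaced by $1$.

\section{Consequences and sharpness}\label{s:cons}

\subsection{Fourier and polynomial approximation}

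In this subsection $\eta=0$ and the decoder is \eqref{robust}.

\begin{corollary}\label{c:fourier}
Suppose that $u_i\le\Theta$ on $I_K$, and take $w_i=1$ and $s=k$. If $m\gtrsim\Theta^2k\log(2N/\epsilon)$, then for each $f\in L^2_\nu$, with probability at least $1-\epsilon$,
\[
\|f-\hat f\|_{L^2_\nu}\lesssim\min_{\Delta\subseteq I_K,\ |\Delta|\le k}\|f-f_\Delta\|_{L^2_\nu}.
\]
This remains true if only the $k$ largest entries of $\hat x$ are kept. It applies with $\Theta=1$ to every finite abelian group of order $N$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{t:main} to a nonempty minimizing $\Delta$, for which $M\le2\Theta^2k$. Keeping the $k$ largest entries moves $\hat x$ by at most $\|\hat x-P_\Delta x\|$.
\end{proof}

\begin{corollary}
For tensor Chebyshev or Legendre polynomials, take $w=u$, $s=k^\theta$ and $I_K=I_k^{HC}$. If
\[
m\gtrsim k^\theta\big(\min\{d+\log k,\ \log(2d)\log(2k)\}+\log(\epsilon^{-1})\big),
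\]
then for each $f\in L^2_\nu$, with probability at least $1-\epsilon$,
\[
\|f-\hat f\|_{L^2_\nu}\lesssim\min\{\|f-f_\Delta\|_{L^2_\nu}:\Delta\text{ lower},\ |\Delta|\le k\}.
\]
\end{corollary}

\begin{proof}
Here $\kappa\le1$ and $M\le2k^\theta$. Use Theorem \ref{t:main} and \eqref{hc}.
\end{proof}

\subsection{The number of samples is optimal}

The next result combines two standard arguments, which we include for completeness. In its setting $M\le2k$.

\begin{proposition}\label{p:lower}
Consider the Walsh system with $N=2^n$. Let $k=2^r$ with $1\le r\le n$, and let $\epsilon\le1/4$. If some decoder recovers each $k$-sparse function exactly from $m$ independent uniform samples with probability at least $1-\epsilon$, then $m\gtrsim k\log(N/\epsilon)$.
\end{proposition}

\begin{proof}
First let $f$ be a uniformly random $\{0,1\}$-valued function of the first $r$ coordinates. It is $k$-sparse. The number of unsampled patterns of these coordinates has mean $a=k(1-1/k)^m$ and second moment at most $a+a^2$. So some pattern is missed with probability at least $a/(1+a)$, and the decoder then fails with conditional probability at least $1/2$. Hence $a\le4\epsilon$, which gives $m\gtrsim k\log(k/\epsilon)$.

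Next let $f=1_{W^\perp}$, where $W$ is a uniformly random subspace of dimension $r$. There are at least $2^{r(n-r)}$ such subspaces. For $t\ne0$ the probability that $f(t)=1$ is at most $1/k$, so each value has entropy at most $3r/k$ bits given its location. Fano's inequality yields $3rm/k\ge\frac34r(n-r)-1$. Together the two bounds prove the claim.
\end{proof}

\subsection{The interpolatory decoder must lose a logarithm}

We adapt the second moment argument of B\l asiok, Lopatto, Luh, Marcinek and Rao \cite{BLLMR}. Their obstruction concerns uniform recovery, whereas here the signal is fixed before sampling.

\begin{theorem}\label{t:bplower}
Consider the Walsh system with $N=2^n$, $w_i=1$ and $\eta=0$. Let $n$ be sufficiently large and $n\le m\le2^{n/4}$. There is a vector $x$ with $\|x\|_1=1$ and $\|x\|\le m^{-1/2}$ such that, with probability at least $1/10$, some minimizer of \eqref{bp} satisfies
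\[
\|x-\hat x\|\gtrsim\sqrt{n\log(2m/n)/m}.
\]
\end{theorem}

For $m\asymp s\log N$ this error is at least of order $\sqrt{\log(2s)}\,\|x-P_\Delta x\|_1/\sqrt s$, whatever $\Delta$ is. Thus the factor $\Lambda$ in \eqref{bperr} has the right order at the threshold \eqref{mcond}. For the same signal, Theorem \ref{t:main} gives an error $O(m^{-1/2})$.

\begin{proof}
Choose a subspace $V$ with $m\le|V|<2m$, and let $x=1_V/|V|$, so that $f=1_{V^\perp}$. Let $r$ be the least positive integer with $m\le rn2^r/40$. Then $r\gtrsim\log(2m/n)$ and $2^r\le160m/(rn)\le m/4$. In particular $r\le n/4$.

Condition on $t_1$ and fix an $(n-1)$-dimensional subspace of $t_1^\perp$. Let $Z$ count its $r$-dimensional subspaces $W$ for which $t_2,\dots,t_m\notin W^\perp$. If $\dim(W\cap W')=j$, a uniform point avoids both $W^\perp$ and $W'^\perp$ with probability
\[
(1-2^{-r})^2\Big(1+\frac{2^j-1}{(2^r-1)^2}\Big).
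\]
A subspace $W$ has at most $2^{rj}$ subspaces of dimension $j$. Each lies in a uniformly random $W'$ with probability at most $2^{-(n-1-r)j}$. For $1\le j\le r$ we also have
\[
m\frac{2^j-1}{(2^r-1)^2}\le4m2^{j-2r}\le\frac{nr2^{j-r}}{10}\le\frac{nj}{10}.
\]
Consequently
\[
\frac{\E Z^2}{(\E Z)^2}\le1+\sum_{j\ge1}2^{-(n-1-2r)j}\e^{nj/10}=1+o(1),
\]
and $Z>0$ with probability $1-o(1)$ as $n\to\infty$.

The points $t_2,\dots,t_m$ all avoid $V^\perp$ with probability at least $1/\e$. Hence, with probability at least $(1/\e-o(1))/(2m)$, the point $t_1$ is the only one in $V^\perp$ and $Z>0$. The corresponding events for the $m$ indices are disjoint, so one of them occurs with probability at least $1/10$.

On this event $\hat x=1_W/|W|$ interpolates the data. One data value equals $1$, so every feasible vector has $\ell^1$ norm at least $1$, and $\hat x$ is a minimizer. Finally, $\|\hat x-x\|\ge2^{-r/2}-m^{-1/2}\ge2^{-r/2}/2$.
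\end{proof}

\section{Proofs of Theorems \ref{t:main} and \ref{t:bp}}\label{s:proof}

We compare $\hat x$ with an approximate solution of a problem restricted to a deterministic set $T\supseteq\Delta$, in the spirit of the primal--dual witness method \cite{W}. Below the RIP threshold, the available lower estimate for the sampling matrix loses the factor $\Lambda\le2\sqrt p$. We offset this loss by solving the restricted optimality conditions to accuracy of order $1/\sqrt p$. The main task is to do so with a vector that takes only $\e^{O(p)}$ possible values, since a union bound then gives the optimality conditions outside $T$.

After multiplying $f$ and each $\phi_j$ by $\sqrt{\nu/\mu}$, we may assume that $\nu=\mu$ and $|\phi_j|\le u_j$. Coefficient vectors other than $x$ are indexed by $I_K$. Put
\[
\Phi z=\sum_jz_j\phi_j,\qquad\ip gh_m=\frac1m\sum_{i=1}^mg(t_i)\overline{h(t_i)},\qquad\Phi^*g=(\ip g{\phi_j}_m)_{j\in I_K}.
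\]
We write $\|\cdot\|_m$ for the associated seminorm, and use the same notation for vectors in $\C^m$. In particular $\|e\|_m\le\eta/\sqrt m$.

Let $\omega_j=w_j/(8\sqrt s)$. Then $|\Delta|_\omega\le1/64$, and $u_j\le8\sqrt M\omega_j$ for $j\notin\Delta$. Call $T$ \emph{admissible} if $\Delta\subseteq T\subseteq I_K$ and $|T|_\omega\le900$. For such $T$,
\begin{equation}\label{adm}
|T|_u\le241^2M,\qquad\|v\|_{1,u}\le241\sqrt M\big(\|v\|+\|P_T^\perp v\|_{1,\omega}\big).
\end{equation}
Let $C_2\ge5$ be the universal constant of Lemma \ref{l:lower} below, and set
\[
C_1=8C_2,\qquad\beta=10^{-5}/C_1,\qquad\delta=\beta/\sqrt p,\qquad H_0=10^6\sqrt M/\beta.
\]
Thus $\Lambda\delta\le2\beta$ and $241\sqrt M/H_0\le\beta/4000$. The constant $C_0$ is chosen last.

For $H\in[H_0,\infty]$ consider the problem
\begin{equation}\label{general}
\min_z\ \|z\|_{1,\omega}+\max\big\{\Re\ip{y-\Phi z}\xi_m:\ \xi\in\C^m,\ \|\xi\|_m\le1,\ \|\xi\|_\infty\le H\big\}.
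\end{equation}
For $H=\infty$ this is \eqref{sr} divided by $\sqrt m$. For finite $H$, the maximum equals $\min_b\{\|y-\Phi z-b\|_m+H\|b\|_1/m\}$. So \eqref{robust} is the case $H=\sqrt{m/p}/16$, which exceeds $H_0$ when $C_0$ is large. Let $\psi_H$ be the nearest-point projection of $\C$ onto the disc of radius $H$, and define the clipped residual
\[
\xi_\tau(z)=\psi_H\big((f-\Phi z)/\tau\big),\qquad\tau>0.
\]

\subsection{Dual certificate}

Let $\hat x$ minimize \eqref{general}. By the subdifferential sum rule there is a maximizing $\hat\xi$ with $\Phi^*\hat\xi\in\partial\|\hat x\|_{1,\omega}$. The residual lies in the normal cone at $\hat\xi$ of the intersection of the two balls. Both balls contain $0$ in their interior, so this cone is the sum of their normal cones. Hence
\begin{equation}\label{kkt}
y-\Phi\hat x=\hat\tau\hat\xi+\hat b.
\end{equation}
Here $\hat\tau\ge0$, $\|\hat\xi\|_m=1$ if $\hat\tau>0$, and $\hat b_i$ is a nonnegative multiple of $\hat\xi_i$ that vanishes unless $|\hat\xi_i|=H$. We fix one such triple for each minimizer.

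\begin{definition}
A \emph{certificate at scale $\tau$} consists of an admissible set $T$ and a vector $z$ supported in $T$ such that, with $\xi=\xi_\tau(z)$:
\begin{enumerate}
\item[(i)] $\|P_T\Phi^*\Phi P_T-P_T\|\le\beta/2$;
\item[(ii)] $\|v\|\le C_1(\|\Phi v\|_m+\Lambda\|P_T^\perp v\|_{1,\omega})$ for all $v$;
\item[(iii)] $\|P_T(\Phi^*\xi-\gamma)\|\le\delta$ for some $\gamma\in\partial\|z\|_{1,\omega}$;
\item[(iv)] $|(\Phi^*\xi)_j|\le\omega_j/2$ for $j\notin T$;
\item[(v)] $\|\xi\|_m\le20$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{l:cert}
Let $(T,z)$ be a certificate at scale $\tau$, let $\hat x$ minimize \eqref{general}, and put $E=|\tau-\hat\tau|+\|e\|_m$.
\begin{enumerate}
\item[(a)] We have $\|\hat x-z\|+\|P_T^\perp\hat x\|_{1,\omega}\lesssim\tau+\Lambda E$.
\item[(b)] Suppose that $\|e\|_m\le\tau/200$. If $\|\xi\|_m\le1/2$, then $\hat\tau\le\tau$. If $\hat\tau\le\tau$, then $\|\xi\|_m\le2$.
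\item[(c)] Every vector $z'$ satisfies $\|z'-z\|\lesssim\Lambda\big(\|\Phi(z'-z)\|_m+(\|z'\|_{1,\omega}-\|z\|_{1,\omega})_+\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $v=\hat x-z$ and $h=\|P_T^\perp v\|_{1,\omega}$. On the sample write $f-\Phi z=\tau\xi+b$. Then $b$ is related to $\xi$ as $\hat b$ is to $\hat\xi$, and so $\Re\ip{b-\hat b}{\xi-\hat\xi}_m\ge0$. By \eqref{kkt},
\begin{equation}\label{Phiv}
\Phi v=e+\tau\xi-\hat\tau\hat\xi+b-\hat b.
\end{equation}
Monotonicity of the subdifferential on $T$, together with (iii) and (iv), gives
\[
\Re\ip{\Phi v}{\hat\xi-\xi}_m=\Re\ip v{\Phi^*\hat\xi-\Phi^*\xi}\ge h/2-\delta\|v\|.
\]
Insert \eqref{Phiv} and use $\|\xi-\hat\xi\|_m\le21$. This yields
\begin{equation}\label{key}
h/2+\Re\ip{\tau\xi-\hat\tau\hat\xi}{\xi-\hat\xi}_m\le\delta\|v\|+21\|e\|_m.
\end{equation}
Since $\tau\xi-\hat\tau\hat\xi=\tau(\xi-\hat\xi)+(\tau-\hat\tau)\hat\xi$, the inner product has real part at least $-21|\tau-\hat\tau|$. Therefore $h\le2\delta\|v\|+42E$.

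The vector $b-\hat b$ is supported on a fraction at most $401/H^2$ of the sample. On those points we use $|\Phi v|\le\|v\|_{1,u}$, and on the others we use \eqref{Phiv}. By \eqref{adm},
\[
\|\Phi v\|_m\le21\tau+E+21\|v\|_{1,u}/H\le21\tau+E+\beta(\|v\|+h).
\]
Now (ii) and $\Lambda\delta\le2\beta$ give $\|v\|\le C_1(21\tau+85\Lambda E+9\beta\|v\|)$. Hence
\[
\|v\|\le100C_1(\tau+\Lambda E),\qquad\delta\|v\|\le(\tau+E)/100.
\]
With the bound for $h$, this proves (a).

If $\|e\|_m\le\tau/200$, then \eqref{key} and the Cauchy--Schwarz inequality imply
\[
\big(\tau\|\xi\|_m-\hat\tau\|\hat\xi\|_m\big)\big(\|\xi\|_m-\|\hat\xi\|_m\big)\le\frac{\tau+E}{100}+21\|e\|_m\le\frac{\max\{\tau,\hat\tau\}}5.
\]
If $\|\xi\|_m\le1/2$ and $\hat\tau>\tau$, then $\|\hat\xi\|_m=1$ and the left side is at least $\hat\tau/4$. If $\hat\tau\le\tau$ and $\|\xi\|_m>2$, it is at least $\tau$. Both cases are impossible, which proves (b).

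For (c), let $v=z'-z$ and define $h$ as before. By (iii) and (iv),
\[
\|z'\|_{1,\omega}-\|z\|_{1,\omega}\ge\Re\ip{P_Tv}\gamma+h\ge\Re\ip{\Phi v}\xi_m-\delta\|v\|+h/2.
\]
Use (v) to bound $h$, substitute in (ii), and absorb the term $2C_1\Lambda\delta\|v\|$.
\end{proof}

\subsection{Technical lemmas}

We use the following standard forms of the Bernstein, Chernoff and Talagrand inequalities; see \cite[Chs.~7--8]{FR} and \cite[Chs.~2 and 6]{BLM}.
\begin{enumerate}
\item[(P1)] Let $Y_i$ be i.i.d.\ vectors of length at most $N$, with $\|Y_i\|^2\le R$ and $\|\E Y_iY_i^*\|\le1$. For $0<\alpha\le1$, we have $\|\frac1m\sum_iY_iY_i^*-\E Y_1Y_1^*\|\le\alpha$ except with probability $2N\exp(-3m\alpha^2/(8R))$.
\item[(P2)] For bounded $g$, we have $|\frac1m\sum_ig(t_i)-\E g|\lesssim\|g\|_{L^2}\sqrt{q/m}+\|g\|_\infty q/m$ except with probability $4\e^{-q}$.
\item[(P3)] For bounded $g$, we have $\|g\|_m^2\le2\|g\|_{L^2}^2+\|g\|_\infty^2q/m$ except with probability $\e^{-q}$. Also $\|g\|_m^2\ge\frac34\|g\|_{L^2}^2$ except with probability $\exp(-m\|g\|_{L^2}^2/(32\|g\|_\infty^2))$.
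\item[(P4)] A convex $G$-Lipschitz function $Y$ of independent uniform signs satisfies $Y\le\E Y+G\sqrt{8q}$ except with probability $\e^{-q}$.
\end{enumerate}

The first lemma shows that an empirical mean lies near a small deterministic set. Its proof combines an entropy argument for conditioned samples, in the manner of Csisz\'ar \cite{Cs}, with a packing argument of Fano type.

\begin{lemma}\label{l:net}
Let $X_1,\dots,X_m$ be i.i.d.\ vectors in a finite-dimensional Hilbert space, with average $\bar X$. Let $R,q>0$, and let $1\le n\le m$ be an integer. There is a deterministic set $\mathcal N$ with $|\mathcal N|\le4\e^{8qn/m}$ such that
\[
\mathbb P\Big(\frac1m\sum_i\|X_i\|^2\le R^2\ \text{ and }\ \dist(\bar X,\mathcal N)>\frac{8R}{\sqrt n}\Big)\le\e^{-q}.
\]
\end{lemma}

\begin{proof}
Let $\pi_0$ be the law of $X_1$, and let $\KL$ denote relative entropy. Let $\mathcal C$ be the set of means of probability measures $\pi$ with
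\[
\KL(\pi\|\pi_0)\le4q/m,\qquad\int\|X\|^2\,d\pi\le4R^2.
\]
For such $\pi$, Chebyshev's inequality shows that the average of $n$ independent draws lies within $3R/\sqrt n$ of its mean with probability at least $1/2$. For any measures $Q,Q_0$ and event $A$, data processing gives $Q(A)\log(1/Q_0(A))\le\KL(Q\|Q_0)+\log2$. So the same event has probability at least $\frac14\e^{-8qn/m}$ under $\pi_0^{\otimes n}$. Means that are more than $6R/\sqrt n$ apart give disjoint events. A maximal separated set is therefore a $6R/\sqrt n$-net $\mathcal N$ of $\mathcal C$ of the required size.

It remains to bound the probability of the event $A$ that $\frac1m\sum_i\|X_i\|^2\le R^2$ and $\dist(\bar X,\mathcal C)>2R/\sqrt m$. Suppose that it exceeds $\e^{-q}$, and let $Q$ be the law conditioned on $A$. Let $\pi_i$ be the conditional law of $X_i$ given $X_1,\dots,X_{i-1}$ under $Q$, and put $\bar\pi=\frac1m\sum_{i=1}^m\pi_i$. Then
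\[
\E_Q\KL(\bar\pi\|\pi_0)\le\frac qm,\qquad\E_Q\int\|X\|^2d\bar\pi\le R^2,\qquad\E_Q\Big\|\bar X-\int X\,d\bar\pi\Big\|^2\le\frac{R^2}m.
\]
The first bound follows from convexity and the chain rule, since $\KL(Q\|\pi_0^{\otimes m})<q$. The second follows from the definition of $A$. The third uses, in addition, the orthogonality of martingale differences.

By Markov's inequality, with $Q$-probability at least $1/4$ all three random quantities are at most four times their bounds. Then $\dist(\bar X,\mathcal C)\le2R/\sqrt m$, which contradicts $Q(A)=1$.
\end{proof}

The second lemma is a lower estimate of the weak RIP type introduced in \cite{CP}. The decomposition by amplitude in its proof follows \cite{HR}. The idea of charging corrections at all amplitudes to one potential, and counting them on a double sample, is due to Burstein, Iosevich and Krause \cite{BIK}. Their theorem does not cover non-flat systems or an unrestricted component on $T$, so we give a full proof.

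\begin{lemma}\label{l:lower}
There is a universal constant $C_2\ge5$ with the following property. If $\emptyset\ne T\subseteq I_K$ and $m\ge C_2|T|_up$, then with probability at least $1-\e^{-10p}$,
\begin{equation}\label{lowerest}
\|v\|\le C_2\big(\|\Phi v\|_m+\sqrt{p\ell/m}\,\|P_T^\perp v\|_{1,u}\big)\qquad\text{for all }v.
\end{equation}
\end{lemma}

\begin{proof}
Let $0<\alpha\le1/3$ be a small number, to be fixed in Step 4. Take $B$ large in terms of $\alpha$, and then $C_2\ge B$ large in terms of both. Constants $C_\alpha$ depend only on $\alpha$ and $B$. Put $R=m/(Bp)\ge|T|_u$.

\medskip\noindent\emph{Step 1: a double sample.} Draw independent points $t'_1,\dots,t'_{2m}$ and independent uniform signs $\sigma_1,\dots,\sigma_m$, and set $\sigma_{m+i}=-\sigma_i$. The points with sign $-1$ form our sample. The others form an independent copy, whose seminorm we denote by $\|\cdot\|_{m'}$.

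Call $t$ \emph{heavy} if $\sum_{j\in I_K}|\phi_j(t)|^2>R$, and \emph{light} otherwise. A point is heavy with probability at most $N/R$. By Chernoff's bound, except with probability $\e^{-15p}$ the number $n$ of heavy points satisfies
\begin{equation}\label{heavy}
n\le\min\{2m,12BNp\}.
\end{equation}
Let $\Sigma$ be the diagonal matrix of their signs. For $z$ supported in $T$, let $\bz\in\C^n$ list the values of $\Phi z$ at these points.

Apply (P1) in each half of the double sample, both to $(\overline{\phi_j})_{j\in T}$ and to $1_{\rm light}(\overline{\phi_j})_{j\in I_K}$. Except with probability $4\e^{-15p}$, all $v$ and all $z$ supported in $T$ satisfy
\begin{equation}\label{light}
\Big|\sum_{\rm light}\sigma_i|\Phi v(t_i')|^2\Big|\le2\alpha m\|v\|^2,\qquad|\ip{\Sigma\bz}\bz|\le4\alpha m\|z\|^2,\qquad\|\bz\|^2\le4m\|z\|^2.
\end{equation}
Let $L\ge1$ be the least integer with $n\le4^Lp$. By \eqref{heavy}, $L\le C_\alpha\ell$ and $L\le p+\log(26B)$. In particular $4LR/m\le\alpha^2$ for large $B$.

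\medskip\noindent\emph{Step 2: compression.} Fix $2m$ points satisfying \eqref{heavy}. For $a\in\C^{I_K}$, let $\Psi a\in\C^n$ list the values of $\sum_ja_j\phi_j/u_j$ at the heavy points. With $\rho=1+1/p$ we have $\|\Psi a\|_\infty\le\|a\|_1\le\e\|a\|_\rho$. The uniform convexity inequality \cite{BCL} states that
\[
\tfrac12\big(\|a+b\|_\rho^2+\|a-b\|_\rho^2\big)\ge\|a\|_\rho^2+(\rho-1)\|b\|_\rho^2 .
\]
It implies that if $a'$ has least $\ell^\rho$ norm in a convex set containing $a''$, then
\begin{equation}\label{uc}
\|a''\|_\rho^2-\|a'\|_\rho^2\ge\|a''-a'\|_\rho^2/(2p).
\end{equation}

A \emph{constraint of level $l\in\{1,\dots,L\}$} is a condition $|(\Psi a')_i-c|\le2^{-l-2}$, where $c\in2^{-l-2}(\mathbb Z+\mathrm i\mathbb Z)$ and $|c|\le2$. We record its level with it. There are at most $P=400n4^L$ constraints, and $P/p\le400\cdot16^L$. The number of sets of $k$ constraints is thus at most
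\begin{equation}\label{count}
P^k/k!\le\e^p(P/p)^k\le\exp(p+C_\alpha k\ell).
\end{equation}
The \emph{predictor} of a feasible set of constraints is its unique solution of least $\ell^\rho$ norm.

Let $\bh=\Psi a$ with $\|a\|_1\le1$. Start with no constraints, and treat the levels $l=1,\dots,L$ in order. While the predictor $a'$ has $|(\Psi a')_i-\bh_i|>2^{-l}$ for some $i$, add a constraint of level $l$ at $i$, with $c$ a lattice point nearest to $\bh_i$.

The vector $a$ remains feasible, so every predictor has $\ell^\rho$ norm at most $1$. Each addition moves $(\Psi a')_i$ by at least $2^{-l-1}$. By \eqref{uc}, it raises the squared norm of the predictor by at least $4^{-l}/(8\e^2p)$. So the procedure terminates. If $k_l$ is the total number of constraints at the end of level $l$, summing a geometric series gives
\begin{equation}\label{budget}
\sum_l4^{-l}k_l\lesssim p.
\end{equation}

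Let $\bh^l$ be the image under $\Psi$ of the predictor at the end of level $l$, and let $\bh^0=0$. Then $\|\bh^l-\bh\|_\infty\le2^{-l}$. Define
\[
J_l=\{i:|\bh_i^l|\ge2^{-l}/\alpha\}\setminus\bigcup_{l'<l}J_{l'},\qquad\bg^l=\bh^l1_{J_l},\qquad\bg=\sum_{l=1}^L\bg^l.
\]
The pair $(J_l,\bg^l)$ is determined by $l$ and the set of the first $k_l$ constraints. On $J_l$ we have $|\bh_i^{l-1}|<2^{1-l}/\alpha$, and so $\|\bg^l\|_\infty\le G_l:=3\cdot2^{-l}/\alpha$. Moreover $|\bg_i-\bh_i|\le2\alpha|\bh_i|$ on each $J_l$, while $|\bh_i|\le2^{1-L}/\alpha$ outside their union. Hence
\begin{equation}\label{gh}
\|\bh-\bg\|^2\le4\alpha^2\|\bh\|^2+4p/\alpha^2.
\end{equation}

\medskip\noindent\emph{Step 3: the random signs.} Fix $l$ and a feasible set of $k$ constraints of level at most $l$. This fixes $(J_l,\bg^l)$. By Hoeffding's inequality, except with probability $\e^{-q}$,
\[
\ip{\Sigma\bg^l}{\bg^l}\le\sqrt{2q}\,G_l\|\bg^l\|\le\alpha\|\bg^l\|^2+qG_l^2/\alpha.
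\]
Next consider
\[
Y_l=\sup\big\{|\ip{\Sigma\bg^l}\bz|:\ \supp z\subseteq T,\ \|\bz1_{J_l}\|^2+m\|z\|^2/L\le1\big\}.
\]
This is a convex, $\sqrt2G_l$-Lipschitz function of $(\sigma_1,\dots,\sigma_m)$. Also
\[
\E Y_l^2\le\frac Lm\,\E\Big\|\sum_i\sigma_i\bg_i^l\big(\overline{\phi_j(t_i')}\big)_{j\in T}\Big\|^2\le\frac{2LR}m\|\bg^l\|^2.
\]
By (P4), $Y_l^2\le\alpha^2\|\bg^l\|^2+32qG_l^2$ except with probability $\e^{-q}$.

Take $q=C_\alpha\ell(k+p)$ with a sufficiently large constant. By \eqref{count} and $L\le C_\alpha\ell$, both estimates hold for all $l$, all $k$ and all sets of constraints, except with probability $\e^{-15p}$. Now sum over the disjoint sets $J_l$, using \eqref{budget} and the Cauchy--Schwarz inequality. For all $\bh$ as in Step 2 and all $z$ supported in $T$, we obtain
\begin{equation}\label{signs}
\begin{aligned}
\ip{\Sigma\bg}\bg&\le\alpha\|\bg\|^2+C_\alpha p\ell,\\
|\ip{\Sigma\bg}\bz|&\le\big(\alpha^2\|\bg\|^2+C_\alpha p\ell\big)^{1/2}\big(\|\bz\|^2+m\|z\|^2\big)^{1/2}.
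\end{aligned}
\end{equation}

\medskip\noindent\emph{Step 4: comparison of the two halves.} Let $\|P_T^\perp v\|_{1,u}\le1$. Put $z=P_Tv$, and let $\bh$ list the values of $\Phi P_T^\perp v$ at the heavy points. Set
\[
Z^2=m\big(\|v\|^2+\|\Phi v\|_m^2+\|\Phi v\|_{m'}^2\big)+C'_\alpha p\ell,
\]
with $C'_\alpha$ so large that the terms $4p/\alpha^2$ and $C_\alpha p\ell$ in \eqref{gh} and \eqref{signs} are at most $\alpha^2Z^2$. We have $\|\bz+\bh\|\le Z$ and $\|\bz\|\le2Z$. Hence $\|\bh-\bg\|\lesssim\alpha Z$ and $\|\bg\|\lesssim Z$, with constants independent of $\alpha$.

Replacing $\bh$ by $\bg$ in $\ip{\Sigma(\bz+\bh)}{\bz+\bh}$ therefore costs $O(\alpha Z^2)$. So \eqref{light} and \eqref{signs} give
\[
m\big(\|\Phi v\|_{m'}^2-\|\Phi v\|_m^2\big)\lesssim\alpha Z^2.
\]
Fix $\alpha$ so that the resulting bound is at most $Z^2/8$. We have shown that, except with probability $6\e^{-15p}$,
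\begin{equation}\label{halves}
7\|\Phi v\|_{m'}^2\le9\|\Phi v\|_m^2+\|v\|^2+C'_\alpha p\ell/m\qquad\text{whenever }\|P_T^\perp v\|_{1,u}\le1.
\end{equation}

\medskip\noindent\emph{Step 5: removal of the copy.} Condition on a sample for which \eqref{lowerest} fails at some $v$, and scale so that $\|v\|=C_2\sqrt{p\ell/m}$. Then $\|P_T^\perp v\|_{1,u}\le1$ and $\|\Phi v\|_m\le\|v\|/C_2$. For large $B$ and $C_2$ we also have $\|\Phi v\|_\infty\le\sqrt R\|v\|+1\le\sqrt{m/8}\,\|v\|$.

By Chebyshev's inequality, $\|\Phi v\|_{m'}^2\ge\|v\|^2/2$ with conditional probability at least $1/2$. In that case \eqref{halves} would give $7/2\le1+(9+C'_\alpha)/C_2^2$, which is false for large $C_2$. Thus \eqref{lowerest} fails with probability at most $12\e^{-15p}\le\e^{-10p}$.
\end{proof}

\subsection{Construction of the dual certificate}

The certificate in \cite{A} is built by the golfing scheme \cite{G}, which uses fresh samples at each step. We instead run iterative soft thresholding \cite{DDD} on the whole sample, and round each increment by Lemma \ref{l:net}.

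\begin{proposition}\label{p:build}
Assume \eqref{mcond}. Fix a measurable $f$, numbers $H\in[H_0,\infty]$ and $\tau>0$, and a vector $z^-$ with $|\supp z^-|_\omega\le25$. There is a deterministic vector $z^+$ for which the following holds with probability at least $1-\e^{-9p}$. If $\|\xi_\tau(z^-)\|_m\le6$, then there is a certificate $(T,z)$ at scale $\tau$ with $\supp z^-\subseteq T$ and $\|z-z^-\|\le13\tau$, such that:
\begin{enumerate}
\item[(a)] if $\|\xi_\tau(z)\|_m\le2$, then $\|\xi_\tau(z^+)\|_m\le3$ and $|\supp z^+|_\omega\le25$;
\item[(b)] if $\supp z^-\subseteq\Delta$ and $\|\xi_\tau(z^-)\|_m\le1/8$, then $\|\xi_\tau(z)\|_m\le1/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
By scaling we may take $\tau=1$. Write $\xi(z)=\xi_1(z)$.

\medskip\noindent\emph{Setup.} Let $g=\psi_{H_0}(f-\Phi z^-)$, so that $|g|\le|\xi(z^-)|$. If $\|g\|_{L^2}>7$, then (P3) gives $\|g\|_m>6$ with the required probability, and the assertion is vacuous with $z^+=z^-$. So assume that $\|g\|_{L^2}\le7$, and put
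\[
c_j=\ip g{\phi_j}_{L^2},\qquad T=\Delta\cup\supp z^-\cup\{j\in I_K:|c_j|>\omega_j/4\}.
\]
Bessel's inequality gives $|T|_\omega\le1/64+25+16\cdot49$, so $T$ is admissible. It is also deterministic. By (P1) and Lemma \ref{l:lower}, conditions (i) and (ii) hold except with probability $2\e^{-10p}$.

Let $S(a)_j=a_j-\psi_{\omega_j}(a_j)$ be soft thresholding. Both $S$ and $a\mapsto a-S(a)$ are $1$-Lipschitz, and $a-S(a)\in\partial\|S(a)\|_{1,\omega}$. Define $a_0=z^-+P_Tc$ and $z^+=S(a_0)$. Then
\begin{equation}\label{plus}
\|z^+-z^-\|\le\|P_Tc\|+|\supp z^-|_\omega^{1/2}\le12.
\end{equation}
Finally, put
\[
F(z)=z+P_T\Phi^*\xi(z),\qquad g_z=g-\Phi(z-z^-),\qquad\mathcal B=\{z:\supp z\subseteq T,\ \|z-z^-\|\le13\}.
\]

\medskip\noindent\emph{The rounded iteration.} Let $L=\lceil p\rceil$. Given $a_0,\dots,a_l$, put $z_l=S(a_l)$ and
\[
V_0=F(z_0)-a_0,\qquad V_l=F(z_l)-F(z_{l-1})\quad(l\ge1).
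\]
For a fixed history $a_0,\dots,a_l$, the vector $V_l$ is a fixed vector plus the empirical mean of a function $X_l:D\to\C^T$, namely
\[
X_0=\xi(z_0)(\overline{\phi_j})_{j\in T},\qquad X_l=\big(\xi(z_l)-\xi(z_{l-1})\big)(\overline{\phi_j})_{j\in T}.
\]
For $l<L$, apply Lemma \ref{l:net} to this function with
\[
q=24p,\qquad R_l=20\cdot4^{-l}|T|_u^{1/2},\qquad n_l=\lceil4^{-l}m/100\rceil.
\]
Translate the resulting set by the fixed vector, and adjoin $0$. Let $\tilde V_l$ be a point of this set nearest to $V_l$, and put $a_{l+1}=a_l+\tilde V_l$. Since $0$ is available, $\|\tilde V_l\|\le2\|V_l\|$.

The possible histories form a deterministic tree. For large $C_0$, its number of leaves is at most
\[
\prod_{l<L}5\e^{8qn_l/m}\le5^L\exp\big(8q(1/75+L/m)\big)\le\e^{7p}.
\]
Except with probability $L\e^{7p-24p}\le\e^{-10p}$, the exceptional event of Lemma \ref{l:net} occurs at no node of the tree.

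For $z\in\mathcal B$ we have $\|\Phi(z-z^-)\|_\infty\le13|T|_u^{1/2}\le H_0/2$. Hence $\|g_z\|_\infty\le2H_0$ and $\|g_z\|_{L^2}\le20$. Apply (P2) to $g_z\overline{\phi_j}$ with $q=20p$. For large $C_0$, a union bound shows that except with probability $\e^{-10p}$,
\begin{equation}\label{bern}
|(\Phi^*g_z)_j-(c-z+z^-)_j|\le u_j/H_0\qquad(j\in I_K)
\end{equation}
holds for $z=z^-$ and for every possible value of $z_L$ that lies in $\mathcal B$.

The total exceptional probability is at most $4\e^{-10p}\le\e^{-9p}$. From now on we exclude these events and assume that $\|\xi(z^-)\|_m\le6$.

\medskip\noindent\emph{Contraction.} Let $\Omega=\{t:|f-\Phi z^-|>H_0/2\}$. It contains a fraction at most $144/H_0^2$ of the sample. So every $h$ that vanishes outside $\Omega$ satisfies
\begin{equation}\label{spike}
|(\Phi^*h)_j|\le12u_j\|h\|_m/H_0.
\end{equation}
For $z\in\mathcal B$ there is no clipping outside $\Omega$, and therefore $\xi(z)=g_z$ there. By (i), both $\|\xi(z)\|_m$ and $\|g_z\|_m$ are at most $20$. Thus, for the vectors $z$ covered by \eqref{bern},
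\begin{equation}\label{coef}
|(\Phi^*\xi(z))_j-(c-z+z^-)_j|\le481u_j/H_0.
\end{equation}
In particular $\|F(z^-)-a_0\|\le\beta$. For $z,z'\in\mathcal B$, write
\[
F(z)-F(z')=(P_T-P_T\Phi^*\Phi P_T)(z-z')+P_T\Phi^*h,\qquad h=\xi(z)-\xi(z')+\Phi(z-z').
\]
Here $h$ vanishes outside $\Omega$ and $\|h\|_m\le3\|z-z'\|$. By (i) and \eqref{spike}, $F$ is $\beta$-Lipschitz on $\mathcal B$.

Since $z_0=z^+$, it follows from \eqref{plus} that $\|V_0\|\le13\beta$. Also $\|z_{l+1}-z_l\|\le2\|V_l\|$. Induction now gives
\[
\|V_l\|\le13\beta(2\beta)^l,\qquad\|a_l-a_0\|\le30\beta,\qquad z_l\in\mathcal B.
\]
With (i), these bounds show that the empirical mean of $\|X_l\|^2$ is at most $R_l^2$. Lemma \ref{l:net} therefore gives
\[
\|V_l-\tilde V_l\|\le8R_l/\sqrt{n_l}\le1600\cdot2^{-l}\sqrt{|T|_u/m}.
\]

\medskip\noindent\emph{Verification.} Take $z=z_L$ and $\gamma=a_L-z_L\in\partial\|z\|_{1,\omega}$. By telescoping,
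\[
\|P_T\Phi^*\xi(z)-\gamma\|=\|F(z_L)-a_L\|\le\|V_L\|+\sum_{l<L}\|V_l-\tilde V_l\|\le\frac\delta2+3200\sqrt{\frac{|T|_u}m}\le\delta
\]
for large $C_0$. This is (iii). For $j\notin T$, \eqref{coef} gives $|(\Phi^*\xi(z))_j|\le\omega_j/4+481u_j/H_0\le\omega_j/2$, which is (iv). Condition (v) and the bound $\|z-z^-\|\le13$ hold because $z\in\mathcal B$.

Suppose that $\|\xi(z)\|_m\le2$. Since $\|z-z^+\|\le30\beta$, we get $\|\xi(z^+)\|_m\le3$. The entries of $a_0-z^+$ have modulus $\omega_j$ on $\supp z^+$, so
\[
|\supp z^+|_\omega^{1/2}\le\|a_0-z^+\|\le\|\gamma\|+30\beta\le(1+\beta)\|\xi(z)\|_m+\delta+30\beta\le5.
\]
This proves (a).

Under the hypotheses of (b), the bound $\|F(z^-)-a_0\|\le\beta$ gives $\|P_Tc\|\le1/8+2\beta$. Then \eqref{plus} gives $\|z-z^-\|\le1/4+32\beta$. Hence $\|\xi(z)\|_m\le1/8+(1+\beta)(1/4+32\beta)\le1/2$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

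Lemma \ref{l:cert} is effective when $\tau$ is close to the random scale $\hat\tau$. We reach such a scale by descending through a deterministic grid.

It suffices to prove \eqref{mainerr} with an arbitrary $\zeta>0$ added to its right side. Indeed, take $\zeta=1/j$ for $j=1,2,\dots$. With probability at least $1-\epsilon$, infinitely many of the corresponding events occur.

For \eqref{robust}, let $\tau_0=16\mathcal E+200\eta/\sqrt m+\zeta$. Since $H^2=m/(256p)$, (P3) with $q=p$ gives
\begin{equation}\label{start}
\|\xi_{\tau_0}(P_\Delta x)\|_m\le1/8
\end{equation}
except with probability $\e^{-p}\le\epsilon/2$. For \eqref{sr}, use $\mathcal E'$ in place of $\mathcal E$. Markov's inequality or (P3), according to which term attains the minimum in $\mathcal E'$, gives $\|f-f_\Delta\|_m\le\sqrt2\,\mathcal E'$ except with probability $\epsilon/2$. So \eqref{start} holds in this case too.

Let $n=\lceil p\rceil$ and $\tau_k=(1-k/n)\tau_0$ for $0\le k<n$. Put $z^{(0)}=P_\Delta x$. As long as $k<n$ and $|\supp z^{(k)}|_\omega\le25$, apply Proposition \ref{p:build} with $\tau=\tau_k$ and $z^-=z^{(k)}$, and set $z^{(k+1)}=z^+$. This sequence is deterministic. All these applications succeed except with probability $n\e^{-9p}\le\epsilon/2$. Assume that they do, and that \eqref{start} holds.

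Fix a noise vector and a minimizer, and put $\tau^*=\max\{\hat\tau,200\|e\|_m\}$. Proposition \ref{p:build}(b) and Lemma \ref{l:cert}(b) show that $\tau^*\le\tau_0$. Let $k<n$ be the largest index with $\tau_k\ge\tau^*$. We claim that, for $0\le j\le k$, the vector $z^{(j)}$ is defined and
\[
|\supp z^{(j)}|_\omega\le25,\qquad\|\xi_{\tau_j}(z^{(j)})\|_m\le6.
\]
This holds for $j=0$. Suppose that it holds for some $j<k$. The resulting certificate at scale $\tau_j\ge\tau^*$ has $\|\xi\|_m\le2$, by Lemma \ref{l:cert}(b). Proposition \ref{p:build}(a) then gives the support bound for $z^{(j+1)}$, and also $\|\xi_{\tau_j}(z^{(j+1)})\|_m\le3$. Since $\tau_j\le2\tau_{j+1}$, passing to the scale $\tau_{j+1}$ at most doubles the clipped residual. The claim follows.

We thus have a certificate $(T,z)$ at scale $\tau_k$, where $0\le\tau_k-\hat\tau\le\tau_0/n+200\|e\|_m$. Since $\Lambda/n\le2$, Lemma \ref{l:cert}(a) gives
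\[
\|\hat x-z\|+\|P_T^\perp\hat x\|_{1,\omega}\lesssim\tau_0+\Lambda\|e\|_m.
\]

It remains to bound $v=z-P_\Delta x$, which is supported in $T$. At sample points where neither residual is clipped, $\Phi v=\tau_0\xi_{\tau_0}(P_\Delta x)-\tau_k\xi_{\tau_k}(z)$. The other points form a fraction at most $401/H^2$ of the sample. By (i) and \eqref{adm},
\[
\|v\|/2\le\|\Phi v\|_m\le21\tau_0+21\|v\|_{1,u}/H\le21\tau_0+\beta\|v\|.
\]
Therefore $\|\hat x-P_\Delta x\|+\|P_T^\perp\hat x\|_{1,\omega}\lesssim\tau_0+\Lambda\eta/\sqrt m$. The three terms in \eqref{mainerr} are now bounded using, respectively, the triangle inequality, the bound $|T|_\omega\le900$, and \eqref{adm}. \qed

\subsection{Proof of Theorem \ref{t:bp}}

Put $a=\|x-P_\Delta x\|_{1,w}$, and define
\[
\Delta'=\Delta\cup\{j\in I_K:|x_j|>aw_j/s\},\qquad z^-=P_{\Delta'}x.
\]
Then $|\Delta'|_w\le2s$ and $\|P_Kx-z^-\|\le a/\sqrt s$. Apply Proposition \ref{p:build} to the function $\Phi z^-$ in place of $f$, with $H=\infty$ and any $\tau>0$. The initial residual vanishes, so we obtain a certificate $(T,z)$. The quantities $\|z-z^-\|$, $\|\Phi(z-z^-)\|_m$ and $\|z-z^-\|_{1,\omega}$ are all $O(\tau)$. Lemma \ref{l:cert}(c) gives
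\begin{equation}\label{last}
\|\hat x-z^-\|\lesssim\Lambda\Big(\tau+\|\Phi(\hat x-z^-)\|_m+\frac{(\|\hat x\|_{1,w}-\|z^-\|_{1,w})_+}{\sqrt s}\Big).
\end{equation}

By minimality,
\[
\|\hat x\|_{1,w}\le\|x\|_{1,w}+T_{K,w}(x)\le\|z^-\|_{1,w}+a+T_{K,w}(x).
\]
By feasibility, $\|\Phi(\hat x-z^-)\|_m\le2\eta/\sqrt m+\|f-\Phi z^-\|_m$. We have $\|f-\Phi z^-\|_\infty\le\|x-P_Kx\|_{1,u}+\kappa a$ and $\kappa\le\sqrt{M/s}$. So (P3) shows that, except with probability $\e^{-p}$,
\[
\|f-\Phi z^-\|_m\lesssim\|x-P_Kx\|+\frac{\|x-P_Kx\|_{1,u}}{\sqrt M}+\frac a{\sqrt s}.
\]
Insert these bounds in \eqref{last}, add $\|x-z^-\|$, and remove $\tau$ as we removed $\zeta$ above. This proves \eqref{bperr}.

Finally, suppose that $w_j\ge1$ on $I_K\setminus\Delta$. By (P3) with $q=3p$, we have $\|\phi_j\|_m\le2w_j$ for all these $j$, except with probability $\e^{-2p}$. Together with (i), this gives
\[
\|v\|\le2\|\Phi v\|_m+5\|P_T^\perp v\|_{1,w}=2\|\Phi v\|_m+40\sqrt s\,\|P_T^\perp v\|_{1,\omega}\qquad\text{for all }v.
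\]
Since $C_1\ge40$, condition (ii) holds with $\min\{\Lambda,\sqrt s\}$ in place of $\Lambda$, and hence so does Lemma \ref{l:cert}(c). The total failure probability is at most $\e^{-9p}+\e^{-p}+\e^{-2p}\le\epsilon$. \qed

\end{document}
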